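\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\vt}{\vec{\tau}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}

\begin{document}
\title{A Short Proof of the Regularity of\\ 1-1 Integral Cycles.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract :} {\it We give a short proof of the theorem of
Rivi\`ere and Tian according to which a 2-dimensional almost complex integral
cycle is a $J$-holomorphic curve with isolated singularities. The proof rests
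on one inequality for a regularized potential of the cycle, obtained from
Stokes' formula on the product of the cycle with itself. It uses no tangent
cones, no multivalued graphs and no center manifold, and it applies to every
smooth almost complex structure.}

\section{Introduction}

Let $(M^{2p},J)$ be a smooth almost complex manifold. A 2-current $C$ in $M$
is called a {\it 1-1 integral cycle}, or an almost complex integral cycle, if
it has the three properties below.
\begin{itemize}
\item[i)] {\it rectifiability :} $C$ is the integration over an oriented
countably 2-rectifiable set against a locally integrable integer multiplicity
$\theta$.
\item[ii)] {\it closedness :} $C(d\beta)=0$ for every smooth compactly
supported 1-form $\beta$.
\item[iii)] {\it almost complex :} almost every approximate tangent plane is
invariant under $J$ and, this plane being oriented by $J$, one has
$\theta\ge1$.
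\end{itemize}
In \cite{RT2} the sign condition in iii) is implicit: almost complex cycles are
identified there with calibrated ones, and this is used throughout. We keep
that meaning and do not consider multiplicities which change sign.

The regularity problem asks whether such a cycle is a classical curve. For
integrable $J$ the answer is due to King \cite{Ki}; see also \cite{HS}. In real
dimension 4 it was obtained by Taubes \cite{Ta}, with a step completed in
\cite{RT1}. Rivi\`ere and Tian \cite{RT2} treated all dimensions, assuming that
$J$ is locally compatible with a symplectic form. We prove their theorem in the
following form, where that assumption is not needed.

\begin{Th}
\label{main}
Let $C$ be a 1-1 integral cycle in a smooth almost complex manifold $(M,J)$.
There exist a Riemann surface $\Sigma$, without boundary and possibly
disconnected, a smooth proper $J$-holomorphic map $\Phi:\Sigma\to M$ and a
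locally constant positive integer valued function $\theta$ on $\Sigma$ such
that
\[
C(\psi)=\int_\Sigma\theta\,\Phi^*\psi
\]
for every smooth compactly supported 2-form $\psi$. Moreover there is a closed
discrete set $S\subset M$ such that $\Phi^{-1}(S)$ is discrete and $\Phi$
embeds $\Sigma\setminus\Phi^{-1}(S)$ onto $\spt C\setminus S$.
\end{Th}

The statement is known, and only the proof is new. In the locally symplectic
case it also follows from the work of Almgren \cite{Alm} and Chang \cite{Ch} on
area minimizing currents. In general it follows from the theory of
semicalibrated currents of De Lellis, Spadaro and Spolaor \cite{DSS}. These
proofs share one difficulty, namely the points where several sheets are tangent
to one plane. At such a point one builds a surface approximating the average of
the sheets, and then proves a unique continuation property for the distance to
that surface. In \cite{RT2} this takes two epiperimetric inequalities
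\cite{Wh,Ri1}, a Whitney covering, an approximation by holomorphic curves
\cite{Ri2}, a Carleman type estimate and an induction on the density.

We compare the sheets with one another, so that no average is needed. For
$\ep>0$ and $\ell=\log(1/\ep)$ we consider a function $u$ which is essentially
\[
u(x)=\int\frac{d\|C\|(y)}{|x-y|^2+\ep^2}-2\pi\ell .
\]
As $\ep\to0$, the quotient $u/\ell$ tends to $2\pi(\Theta-1)$, where $\Theta$
is the density of $C$. The main point is that $u$ is superharmonic on $C$, up
to the divergence of a vector field whose $L^2$ norm is $O(\sqrt\ell)$. This
gives an estimate for the Dirichlet energy of $u$, which we apply three times.
\begin{itemize}
\item[a)] The energy is $O(\ell^2)$. It follows that $\theta^{-1}C$ is a cycle,
so that we may assume $\theta=1$.
\item[b)] The energy is then $o(\ell^2)$. It follows that some small sphere
about any given point contains no singular point.
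\item[c)] Inside such a sphere the energy is $O(\ell)$. Each singular point
uses a fixed multiple of $\ell$, so there are finitely many of them.
\end{itemize}
In c) the same estimate bounds the total curvature, and this yields the map
$\Phi$. Besides the basic theory of currents and elliptic regularity, we quote
four classical results: the monotonicity formula, Allard's theorem at points of
density close to one, Huber's theorem on complete surfaces, and the removal of
a puncture for $J$-holomorphic maps. The last two are used only after the
singular set has been shown to be discrete.

Several ideas come from earlier work. For integrable $J$, the potential is a
regularization of the one introduced by Skoda \cite{Sk}, and bounding the
points of excess density by a self-intersection is the principle of the
inequalities of Demailly \cite{De}, M\'eo \cite{Me} and Vigny \cite{Vi}. In the
almost complex setting the closest work is that of Zhang \cite{Zh1,Zh2}. He
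observes that the displacement between two points satisfies (\ref{CR}) below,
deduces the positivity of a regularized angular form and of its square on the
product, and bounds in this way the genus and the total curvature of a closed
simple $J$-holomorphic curve. Inequality (\ref{tame}) and the nonnegativity of
$D$ in lemma~\ref{pos} are versions of his estimates. In those papers the curve
is given by a smooth map, and the finiteness of its singular set is an input.
What we add is a local inequality valid on a current of unknown regularity
(lemma~\ref{super}) and the argument a), b), c). The choices of test functions
are the usual ones of potential theory.

Section 2 fixes the notation and recalls what is known at density one. Section
3 contains the pointwise estimates on the product and section 4 the energy
estimate. Step a) is carried out in section 5, and steps b) and c) in section
6. In section 7 we construct $\Phi$.

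\section{Preliminaries}

{\bf Notations :} Our references for currents are \cite{Fe} and \cite{Si}. We
put $\CC=\spt C$. A point of $\CC$ is {\it regular} if $\CC$ is a smooth
embedded surface near it, and $S$ is the closed set formed by the other points
of $\CC$. By the constancy theorem (\cite{Fe}, 4.1.31), $\theta$ is locally
constant on $\CC\setminus S$. By continuity all the tangent planes of
$\CC\setminus S$ are $J$-invariant, so it is a Riemann surface.

\medskip

\noindent{\bf The local setting :} Fix $x_0\in M$ and coordinates in which
$x_0=0\in\C^p$ and $J(0)=i$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$
for the real Euclidean scalar product and its norm, $B_r(x)$ for the Euclidean
balls, $B_r=B_r(0)$, and $\om_0=\langle i\,\cdot,\cdot\rangle$. The matrix
$L(x)=\frac12(\mathrm{Id}-iJ(x))$ satisfies
\[
L(0)=\mathrm{Id},\qquad L(x)J(x)=iL(x).
\]
After a dilation we may assume that the chart contains $B_5$ and that $L$ is
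invertible there. All computations take place in $B_4$. The letters $K$ and $c$
denote positive constants which may depend on $J$, on $C$ and on the chart, but
never on the parameter $\ep$. Further dependences are shown by a subscript.

We use the Hermitian metric $g_x=\langle L(x)\cdot,L(x)\cdot\rangle$ and the
form $\om_x=L(x)^*\om_0=g_x(J\cdot,\cdot)$, which need not be closed. Let $\mu$
be the mass measure of $C$ for $g$ and $\tau_x$ the approximate tangent plane
at $x$. We put $\vt_x=e_x\wedge Je_x$, where $e_x$ is any $g$-unit vector of
$\tau_x$. Thus $C(\beta)=\int\beta(\vt)\,d\mu$ and $\om(\vt)=1$.

For a smooth function $f$, we denote by $\nabla f$ its gradient {\it along}
$\tau_x$. Lengths and products of such gradients are taken with $g$. We put
$d^cf=-df\circ J$. If $f_1$ or $f_2$ has compact support, then
\begin{equation}
\label{parts}
\int\nabla f_1\cdot\nabla f_2\,d\mu=C(df_1\wedge d^cf_2)=-C(f_1\,dd^cf_2).
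\end{equation}

\begin{Lm}
\label{allard}
{\bf (Monotonicity and Allard's theorem.)} For $x\in B_3$ and $r\le1$ one has
$\mu(B_r(x))\le Kr^2$. The density
$\Theta(x)=\lim_{r\to0}\mu(B^g_r(x))/\pi r^2$, defined with geodesic balls,
exists and is at least $1$ at every point of $\CC\cap B_3$, and $\Theta=\theta$
almost everywhere. There is $\delta>0$ such that $\Theta\ge1+\delta$ on
$S\cap B_3$.
\end{Lm}

\pf{lemma~\ref{allard}} Let $V$ be a vector field with compact support in $B_4$
and let $F_t$ be its flow. By Wirtinger's inequality
$|F_{t*}\vt|_g\ge\om(F_{t*}\vt)$, with equality at $t=0$. The two sides
therefore have the same derivative at $t=0$, and
\[
\int\mathrm{div}_\tau V\,d\mu=C(d\iota_V\om+\iota_Vd\om)=C(\iota_Vd\om)
\le K\int|V|\,d\mu .
\]
After an isometric embedding in a Euclidean space, $C$ thus defines an integral
varifold with bounded mean curvature. The monotonicity formula (\cite{Si},
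\S17) states that $e^{Kr}r^{-2}$ times the mass in the ball of radius $r$ is
nondecreasing for small $r$. It gives the mass bound, and the existence and
upper semicontinuity of $\Theta$. By rectifiability $\Theta=\theta$ almost
everywhere, hence $\Theta\ge1$ on the support.

Allard's theorem (\cite{All}; \cite{Si}, \S24) provides $\delta>0$ such that
the support is a $C^{1,1/2}$ surface near each of its points where
$\Theta<1+\delta$. Write this surface as a graph over its tangent plane. The
$J$-invariance of the tangent planes is then a first order elliptic system with
smooth coefficients, so the graph is smooth.\cqfd

For $0<\ep<1/3$ we set
\[
v(x,y)=L(x)(y-x),\qquad h=|v|^2+\ep^2,\qquad\ell=\log\frac1\ep .
\]
The length $|v|$ is comparable to $|x-y|$, and its ratio to the geodesic
distance tends to $1$ as $y\to x$. Summing the mass bound over dyadic annuli we
obtain, for $x\in B_3$,
\begin{equation}
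\label{ker}
\int_{B_3}\frac{d\mu(y)}{h^{1/2}}\le K,\qquad
\int_{B_3}\frac{d\mu(y)}{h}\le K\ell,\qquad
\int_{B_3}\frac{d\mu(y)}{h^{3/2}}\le\frac K\ep .
\end{equation}
The same bounds hold when $y$ is fixed and one integrates in $x$.

\section{A taming form on the product.}

We equip $B_4\times B_4$ with $\JJ=J\oplus J$ and $\widehat\om=\om\oplus\om$.
For a tangent vector $X=(\xi,\eta)$ at $(x,y)$,
\begin{equation}
\label{dv}
dv(X)=L(x)(\eta-\xi)+O(|v|\,|\xi|).
\end{equation}
Since $LJ=iL$ and $J(y)-J(x)=O(|v|)$, it follows that
\begin{equation}
\label{CR}
dv(\JJ X)=i\,dv(X)+R(X),\qquad|R(X)|\le K|v|\,|X| .
\end{equation}
Consider the smooth function and forms
\[
\phi=\frac12\log h,\qquad\alpha=\frac{\langle iv,dv\rangle}{h},\qquad
\Om=d\alpha,\qquad\kappa=\frac{v^*\om_0}{h}.
\]
We have $|\alpha|\le Kh^{-1/2}$. From $d\langle iv,dv\rangle=2v^*\om_0$ we get
\begin{equation}
\label{dkappa}
\Om=2\kappa-2\,d\phi\wedge\alpha,\qquad
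d\kappa=-2\,d\phi\wedge\kappa=-d\phi\wedge\Om .
\end{equation}
The first identity says that $\Om(X,X')=\gamma(i\,dv(X),dv(X'))$, where
$\gamma$ is the $i$-invariant scalar product on $\C^p$ given by
\begin{equation}
\label{gamma}
|Y|^2_\gamma=\frac{2|Y|^2}{h}
-\frac{2\langle v,Y\rangle^2+2\langle iv,Y\rangle^2}{h^2}
=\frac{2\ep^2|Y|^2+2|v|^2|Y^\perp|^2}{h^2}.
\end{equation}
Here $Y^\perp$ is the component of $Y$ orthogonal to $\C v$. Up to scaling,
$\gamma$ is the Fubini--Study metric. As $|Y|_\gamma^2\le2|Y|^2/h$, estimate
(\ref{CR}) gives
\begin{equation}
\label{Rg}
|R(X)|_\gamma\le K|X| .
\end{equation}
Now $\Om(X,\JJ X)=|dv(X)|^2_\gamma+\gamma(i\,dv(X),R(X))$. We can therefore fix
a constant $A$, independent of $\ep$, such that $\tOm=\Om+A\widehat\om$ and
$H(X)=\tOm(X,\JJ X)$ satisfy
\begin{equation}
\label{tame}
\frac12|dv(X)|^2_\gamma+|X|^2\le H(X)\le2|dv(X)|^2_\gamma+K|X|^2 .
\end{equation}

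Let $x,y\in B_3$ be two points where $C$ has a tangent plane. We view $\tau_x$
and $\tau_y$ as subspaces of $P=\tau_x\oplus\tau_y$ and define $N(x,y)>0$ and
$D(x,y)$ by
\[
N^2=\tOm(\vt_x)+\tOm(\vt_y)=H(e_x,0)+H(0,e_y),\qquad
D=(\tOm\wedge\tOm)(\vt_x\wedge\vt_y).
\]
By (\ref{tame}) and the triangle inequality,
\begin{equation}
\label{N}
c\le N\le Kh^{-1/2},\qquad|dv(X)|_\gamma\le KN|X|\quad\mbox{for }X\in P .
\end{equation}
We denote by $\Pi_x$ the Euclidean orthogonal projection onto $\tau_x$.

\begin{Lm}
\label{pos}
{\bf (Positivity.)} One has $D\ge0$. If $|x-y|\le\ep$, then
\[
\tOm(\vt_y)\ge c\,\ep^{-2}\qquad\mbox{and}\qquad
D\ge c\,\ep^{-4}|\Pi_x-\Pi_y|^2 .
\]
\end{Lm}

\pf{lemma~\ref{pos}} The form $\tOm$ is nondegenerate on $\tau_y$. Given $e_x$,
there is thus $\eta\in\tau_y$ such that $X_1=(e_x,\eta)$ is $\tOm$-orthogonal
to $\tau_y$. With $X_2=(0,e_y)$ we have
$\vt_x\wedge\vt_y=X_1\wedge\JJ X_1\wedge X_2\wedge\JJ X_2$ and
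$\tOm(X_1,X_2)=\tOm(X_1,\JJ X_2)=0$. Expanding $\tOm\wedge\tOm$ gives
\[
D=2H(X_1)H(X_2)\ge0 .
\]
If $|x-y|\le\ep$, then $|Y|^2_\gamma\ge c\,\ep^{-2}|Y|^2$ by (\ref{gamma}).
Together with (\ref{dv}) and (\ref{tame}), this shows that
$H(\xi,\eta)\ge c\,\ep^{-2}|\xi-\eta|^2$ for all $\xi,\eta$. Hence
$H(X_2)\ge c\,\ep^{-2}$ and
$H(X_1)\ge c\,\ep^{-2}\mathrm{dist}(e_x,\tau_y)^2$. It remains to choose $e_x$
as far as possible from $\tau_y$; the distance is then comparable to
$|\Pi_x-\Pi_y|$.\cqfd

The 4-form in the next lemma vanishes on $P$ when $J$ is constant. In general
it is the source of our main error term.

\begin{Lm}
\label{swap}
{\bf (Exchanging $d$ and $d^c$.)} If $\psi$ is a smooth function of $x$ alone,
then in restriction to $P$
\[
|d\psi\wedge\alpha\wedge\Om+d^c\psi\wedge d\phi\wedge\Om|
\le K|\nabla\psi|\,h^{-1/2}N .
\]
\end{Lm}

\pf{lemma~\ref{swap}} All forms are restricted to $P$. The map $\JJ$ has
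determinant $1$ on $P$, so it leaves the 4-forms unchanged. Thus
$d\psi\wedge\alpha\wedge\Om=-d^c\psi\wedge\JJ^*\alpha\wedge\JJ^*\Om$, and the
form to be estimated equals
\[
d^c\psi\wedge\big[(d\phi-\JJ^*\alpha)\wedge\Om
+\JJ^*\alpha\wedge(\Om-\JJ^*\Om)\big].
\]
By (\ref{CR}), $\JJ^*\alpha-d\phi=\langle iv,R\rangle/h$ is bounded by $K$. By
(\ref{CR}), (\ref{Rg}), (\ref{N}) and the $i$-invariance of $\gamma$, we have
$|\Om-\JJ^*\Om|\le KN$. Finally $|\JJ^*\alpha|\le Kh^{-1/2}$ and
$|\Om|\le KN^2\le Kh^{-1/2}N$.\cqfd

We now fix $\chi\in C_0^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$.
It is always regarded as a function of $y$.

\begin{Lm}
\label{slice}
{\bf (Integration in one variable.)} For $x\in B_3$ and nonnegative
$f,\psi\in C^\infty_0(B_3)$,
\begin{align}
\label{one}
\int f(y)\,\tOm(\vt_y)\,d\mu(y)
&\le K\int\big(f+|\nabla f|\,h^{-1/2}\big)\,d\mu(y),\\
\label{two}
\iint\psi(x)\chi(y)\,N^2\,d\mu\,d\mu&\le K\int(\psi+|\nabla\psi|)\,d\mu .
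\end{align}
\end{Lm}

\pf{lemma~\ref{slice}} Restrict $\alpha$ to $\{x\}\times B_3$. Then
$C(f\,d\alpha)=-C(df\wedge\alpha)$, and (\ref{one}) follows from
$|\alpha|\le Kh^{-1/2}$. The same inequality holds with the two variables
exchanged. To prove (\ref{two}), integrate the term $\tOm(\vt_y)$ of $N^2$
first in $y$, with $f=\chi$, and the term $\tOm(\vt_x)$ first in $x$, with
$f=\psi$. In both cases conclude with the first bound of (\ref{ker}).\cqfd

\section{The potential and its energy.}

For $x\in B_1$ we define the potential $u=u_\ep$ and the error function
$q=q_\ep$ by
\[
u(x)=\int\chi\,\kappa(\vt_y)\,d\mu(y)-2\pi\ell,\qquad
q(x)=1+\int\chi\,h^{-1/2}N\,d\mu(y).
\]
The function $u$ is smooth in $B_1$, and $q$ is defined wherever $\tau_x$
exists.

\begin{Lm}
\label{size}
{\bf (The size of $u$ and $q$.)}
\begin{itemize}
\item[i)] In $B_1$ one has $|u|\le K\ell$ and $|du|\le K/\ep$. Moreover
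$\int_{B_1}q^2\,d\mu\le K\ell$.
\item[ii)] For every $x\in\CC\cap B_1$, $u(x)/\ell\to2\pi(\Theta(x)-1)$ as
$\ep\to0$.
\item[iii)] If $\theta=1$ almost everywhere, then $|u|+q$ is bounded
independently of $\ep$ on each compact subset of $B_1\cap\CC\setminus S$.
\end{itemize}
\end{Lm}

\pf{lemma~\ref{size}} Since the differential of $v$ in $y$ is $L(x)$, we have
$\kappa(\vt_y)=\om_x(\vt_y)/h$. The bounds on $u$ and $du$ follow from
(\ref{ker}). By the Cauchy--Schwarz inequality and (\ref{ker}),
\[
q(x)^2\le2+K\ell\int\chi N^2\,d\mu(y),
\]
and (\ref{two}), with $\psi=1$ on $B_1$, completes the proof of i).

Let $m_x(r)$ be the integral of $\chi\,d\mu$ over $\{y:|v(x,y)|<r\}$. As
$\om_x(\vt_y)=1+O(|v|)$, we get from (\ref{ker})
\[
u(x)+2\pi\ell=\int\frac{\chi}{h}\,d\mu(y)+O(1)
=\int_0^1\frac{2r\,m_x(r)}{(r^2+\ep^2)^2}\,dr+O(1).
\]
Now $m_x(r)=\pi\Theta(x)r^2+o(r^2)$ and
$\int_0^12r^3(r^2+\ep^2)^{-2}dr=2\ell+O(1)$. This proves ii).

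In iii) all the estimates are uniform for $x$ in the given compact set. There
$m_x(r)=\pi r^2+O(r^3)$, so $u$ is bounded. Let $y\in\CC$ be close to $x$ and
let $X\in P$ be a unit vector. Because $\CC$ is smooth near $x$, the vector $v$
lies within $O(|v|^2)$ of the complex line $L(x)\tau_x$. By (\ref{dv}), the
vector $dv(X)$ lies within $O(|v|)$ of the same line. Hence
$|dv(X)^\perp|=O(|v|)$, and (\ref{gamma}) and (\ref{tame}) give
$N=O(1+\ep/h)$. This also holds, by (\ref{N}), when $y$ stays away from $x$.
Therefore $q$ is bounded by (\ref{ker}).\cqfd

\begin{Lm}
\label{super}
{\bf (The potential is almost superharmonic.)} For every nonnegative
$\psi\in C_0^\infty(B_1)$,
\begin{equation}
\label{key}
\iint\psi(x)\chi(y)\,D\,d\mu\,d\mu\le\int\nabla\psi\cdot\nabla u\,d\mu
+K\int(\psi+q\,|\nabla\psi|)\,d\mu .
\end{equation}
\end{Lm}

\pf{lemma~\ref{super}} The product current $Z=C\times C$ acts on 4-forms by
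$Z(\beta)=\iint\beta(\vt_x\wedge\vt_y)\,d\mu\,d\mu$, and $\partial Z=0$
(\cite{Fe}, 4.1.8). Evaluating
$\tOm\wedge\tOm=\Om\wedge\Om+2A\,\tOm\wedge\widehat\om
-A^2\,\widehat\om\wedge\widehat\om$ on $\vt_x\wedge\vt_y$, we find
\[
D\le(\Om\wedge\Om)(\vt_x\wedge\vt_y)+2AN^2 .
\]
In view of (\ref{two}), and since $q\ge1$, it is enough to bound
$Z(\psi\chi\,\Om\wedge\Om)$ by the right-hand side of (\ref{key}). Stokes'
formula gives
\begin{equation}
\label{st1}
Z(\psi\chi\,\Om\wedge\Om)=-Z(\chi\,d\psi\wedge\alpha\wedge\Om)
-Z(\psi\,d\chi\wedge\alpha\wedge\Om).
\end{equation}
On the other hand, by (\ref{parts}), Fubini's theorem, Stokes' formula and
(\ref{dkappa}),
\begin{align}
\int\nabla\psi\cdot\nabla u\,d\mu&=-C\big((u+2\pi\ell)\,dd^c\psi\big)
=-Z(dd^c\psi\wedge\chi\kappa)\notag\\
&=-Z(d^c\psi\wedge d(\chi\kappa))\notag\\
\label{st2}
&=Z(\chi\,d^c\psi\wedge d\phi\wedge\Om)-Z(d^c\psi\wedge d\chi\wedge\kappa).
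\end{align}
In the terms containing $d\chi$ we have $|x-y|\ge1$, so $\alpha$, $\Om$ and
$\kappa$ are bounded by $K$. These terms are therefore at most
$K\int(\psi+|\nabla\psi|)\,d\mu$ in absolute value. By lemma~\ref{swap}, the
first terms on the right of (\ref{st1}) and (\ref{st2}) differ by at most
$K\int q\,|\nabla\psi|\,d\mu$.\cqfd

\begin{Lm}
\label{energy}
{\bf (The energy estimate.)} For every nonnegative $\zeta\in C_0^\infty(B_1)$,
\begin{equation}
\label{en}
\frac1\ell\int\zeta\,|\nabla u|^2\,d\mu+\iint\zeta(x)\chi(y)\,D\,d\mu\,d\mu
\le K_\zeta\Big(1+\int_{\spt d\zeta}(|u|+q)\,d\mu\Big).
\end{equation}
\end{Lm}

\pf{lemma~\ref{energy}} For the second term, take $\psi=\zeta$ in (\ref{key})
and use $\int\nabla\zeta\cdot\nabla u\,d\mu=-C(u\,dd^c\zeta)$.

For the first term, choose $m=K\ell$ with $|u|\le m$ in $B_1$ and take
$\psi=\zeta\,(m-u)$. By (\ref{parts}),
\[
\int\nabla\psi\cdot\nabla u\,d\mu=-\int\zeta\,|\nabla u|^2\,d\mu
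-C\big((mu-u^2/2)\,dd^c\zeta\big).
\]
Since $D\ge0$ and $|\nabla\psi|\le\zeta|\nabla u|+2m|\nabla\zeta|$, inequality
(\ref{key}) yields
\[
\int\zeta\,|\nabla u|^2\,d\mu\le
K_\zeta\,\ell\Big(1+\int_{\spt d\zeta}(|u|+q)\,d\mu\Big)
+K\int\zeta\,q\,|\nabla u|\,d\mu .
\]
The last term is at most
$\frac12\int\zeta|\nabla u|^2d\mu+K\int\zeta q^2d\mu$, and
$\int\zeta q^2d\mu\le K_\zeta\ell$ by lemma~\ref{size}~i).\cqfd

\section{The reduction to multiplicity one.}

\begin{Lm}
\label{reduce}
The current $\theta^{-1}C$ is a 1-1 integral cycle.
\end{Lm}

\pf{lemma~\ref{reduce}} Only closedness has to be checked. It is a local
property and $x_0$ is arbitrary, so we consider a smooth 1-form $\beta$ with
compact support in $B_1$. By lemma~\ref{size}~i), the right-hand side of
(\ref{en}) is $O(\ell)$. Hence
\[
\int_{\spt\beta}|\nabla u|^2\,d\mu\le K_\beta\,\ell^2 .
\]
Let $F$ be a smooth function on $\R$, bounded together with $F'$, which equals
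$1/k$ near each integer $k\ge1$. Put $w=1+u/(2\pi\ell)$. By
lemma~\ref{size}~ii), $w\to\theta$ almost everywhere as $\ep\to0$. Thus
$F(w)\to1/\theta$ and $F'(w)\to0$ almost everywhere. Since $C$ is a cycle,
\[
|C(F(w)\,d\beta)|=|C(F'(w)\,dw\wedge\beta)|
\le K_\beta\Big(\int_{B_1}F'(w)^2\,d\mu\Big)^{1/2}.
\]
By dominated convergence, $C(\theta^{-1}d\beta)=0$.\cqfd

The cycles $C$ and $\theta^{-1}C$ have the same support, hence the same set
$S$. From now on, until the last paragraph of section 7, we replace $C$ by
$\theta^{-1}C$ and so {\it assume that $\theta=1$}. By lemma~\ref{size},
$u/\ell$ is then bounded and tends to $0$ almost everywhere in $B_1$. Therefore
\begin{equation}
\label{small}
\int_{B_1}(u/\ell)^2\,d\mu\longrightarrow0\qquad\mbox{as }\ep\to0 .
\end{equation}

\section{Singular points cannot accumulate.}

The function $u/\ell$ is small on average, but it is not small at a singular
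point. This forces its gradient to be large near that point.

\begin{Lm}
\label{cost}
{\bf (The cost of a singular point.)} There is $c_0>0$ such that, whenever
$a\in S$ and $B_\rho(a)\subset B_1$,
\[
\liminf_{\ep\to0}\ \frac1\ell\int_{B_\rho(a)}
\frac{|\nabla u(y)|}{h(a,y)^{1/2}}\,d\mu(y)\ge c_0 .
\]
\end{Lm}

\pf{lemma~\ref{cost}} Let $\zeta\in C_0^\infty(B_\rho(a))$ satisfy
$0\le\zeta\le1$ and $\zeta=1$ near $a$. We apply (\ref{one}) with $x=a$ and
$f=\zeta\,(u/\ell)^2$.

By lemmas~\ref{allard} and \ref{size}~ii), $\lim u(a)/\ell\ge2\pi\delta$. As
$|du|\le K/\ep$, it follows that $f\ge\delta^2$ on $B_\ep(a)$ for small $\ep$.
On that ball $\tOm(\vt_y)\ge c\,\ep^{-2}$ by lemma~\ref{pos}, and
$\mu(B_\ep(a))\ge c\,\ep^2$ for small $\ep$ because $\Theta(a)\ge1$. The
integrand being nonnegative elsewhere, the left-hand side of (\ref{one}) is at
least $c\,\delta^2$.

Since $|u|\le K\ell$, the right-hand side is at most
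\[
K\int\big(\zeta+|\nabla\zeta|\,h^{-1/2}\big)(u/\ell)^2\,d\mu
+\frac K\ell\int_{B_\rho(a)}|\nabla u|\,h^{-1/2}\,d\mu .
\]
The first integral tends to $0$ by (\ref{small}), because $\nabla\zeta$
vanishes near $a$. The constants $c$ and $K$ do not depend on $a$ or $\rho$,
and the lemma follows.\cqfd

\begin{Lm}
\label{sphere}
{\bf (A sphere without singular points.)} There is $r\in(0,1/2)$ such that
$S\cap\partial B_r=\emptyset$.
\end{Lm}

\pf{lemma~\ref{sphere}} By (\ref{small}) and lemma~\ref{size}~i), the
right-hand side of (\ref{en}) is now $o(\ell)$. Hence
$\int_{B_{1/2}}|\nabla u|^2d\mu=o(\ell^2)$. Choose $\ep_k\to0$ so fast that,
with $\ell_k=\log(1/\ep_k)$, the function
\[
G=\Big(\sum_k\ell_k^{-2}\,|\nabla u_{\ep_k}|^2\Big)^{1/2}
\]
belongs to $L^2(B_{1/2},\mu)$. Let $r\in(0,1/2)$ be a point where the monotone
function $t\mapsto\int_{B_t}G^2d\mu$ is differentiable, and let $|a|=r$. Since
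$B_s(a)\subset B_{r+s}\setminus B_{r-s}$, we have
$\int_{B_s(a)}G^2d\mu\le K_r\,s$ for small $s$. By the Cauchy--Schwarz
inequality and the mass bound, $\int_{B_s(a)}G\,d\mu\le K_r\,s^{3/2}$. Summing
over dyadic annuli we obtain, for small $\rho$ and all $k$,
\[
\frac1{\ell_k}\int_{B_\rho(a)}\frac{|\nabla u_{\ep_k}|}{h(a,y)^{1/2}}\,d\mu(y)
\le K\int_{B_\rho(a)}\frac{G(y)}{|y-a|}\,d\mu(y)\le K_r\sqrt\rho .
\]
For $\rho$ small enough this is less than $c_0$, so $a\notin S$ by
lemma~\ref{cost}.\cqfd

Fix such a radius $r$. As $S$ is closed, we can choose a nonnegative
$\zeta\in C_0^\infty(B_1)$ with $\zeta=1$ on $B_r$ and
$S\cap\spt d\zeta=\emptyset$. By lemma~\ref{size}~iii), the right-hand side of
(\ref{en}) is then bounded independently of $\ep$. Thus
\begin{equation}
\label{final}
\int_{B_r}|\nabla u|^2\,d\mu\le K_r\,\ell,\qquad
\iint_{B_r\times B_2}D\,d\mu\,d\mu\le K_r .
\end{equation}

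\begin{Lm}
\label{finite}
The set $S\cap B_r$ is finite.
\end{Lm}

\pf{lemma~\ref{finite}} Let $a_1,\dots,a_n$ be distinct points of $S\cap B_r$,
and take disjoint balls $B_\rho(a_j)\subset B_r$. For small $\ep$,
lemma~\ref{cost}, the Cauchy--Schwarz inequality and (\ref{ker}) give
\[
\Big(\frac{c_0\,\ell}{2}\Big)^2\le K\ell\int_{B_\rho(a_j)}|\nabla u|^2\,d\mu,
\qquad j=1,\dots,n .
\]
Summing over $j$ and using (\ref{final}), we find $nc_0^2\le4KK_r$.\cqfd

Since $x_0$ was arbitrary, $S$ is a closed discrete subset of $M$.

\section{The parametrization near a singular point.}

We now take $x_0\in S$ as the center of the chart. It remains to show that the
Riemann surface $\CC\setminus S$ has finitely many ends at $x_0$, and that each
of them is a punctured disc.

\begin{Lm}
\label{curv}
{\bf (Finite total curvature.)} The Gauss curvature $k_g$ of the metric induced
by $g$ is integrable on $B_r\cap\CC\setminus S$.
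\end{Lm}

\pf{lemma~\ref{curv}} Let $x\in B_r$ be a regular point. By lemma~\ref{pos} and
Taylor's formula for the smooth map $\Pi$,
\[
\liminf_{\ep\to0}\int_{B_2}D\,d\mu(y)\ge
c\,\liminf_{\ep\to0}\,\ep^{-4}\int_{B_\ep(x)}|\Pi_x-\Pi_y|^2\,d\mu(y)
\ge c\,|\nabla\Pi|^2(x).
\]
Fatou's lemma and (\ref{final}) show that $|\nabla\Pi|^2$ is integrable on
$B_r\cap\CC\setminus S$. The second fundamental form for $g$ is bounded by
$K(1+|\nabla\Pi|)$, so $|k_g|\le K(1+|\nabla\Pi|^2)$ by the Gauss
equation.\cqfd

We shall use the two following results.
\begin{itemize}
\item[i)] {\it Huber's theorem} \cite{Hu} : a connected oriented complete
Riemannian surface without boundary, on which the negative part of the Gauss
curvature is integrable, is conformally a compact Riemann surface with finitely
many points removed.
\item[ii)] {\it Removal of a puncture} (\cite{Gr}; \cite{Hum}, chapter III) : a
$J$-holomorphic map of finite area, defined on a punctured disc and having a
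limit at the puncture, extends to a smooth $J$-holomorphic map on the disc.
\end{itemize}

\pf{theorem~\ref{main}} On $\CC\setminus S$ the Laplacian of the induced metric
is $\Delta f=dd^cf(\vt)$. We have $J(y)=i+O(|y|)$, and $\log|y|$ is
plurisubharmonic for $i$. Hence, near $0$,
\begin{equation}
\label{lap}
\Delta|y|^2=4+O(|y|),\qquad\Delta\log|y|\ge-\frac{K}{|y|} .
\end{equation}
Choose $\rho<r$ so small that $S\cap\overline{B}_\rho=\{0\}$ and that
$\Delta|y|^2>0$ on
\[
\Sigma_\rho=\CC\cap\overline{B}_\rho\setminus\{0\}.
\]
By Sard's theorem we may also assume that $\CC$ is transverse to
$\partial B_\rho$. Then $\Sigma_\rho$ is a surface bounded by finitely many
circles. On each of its components $|y|^2$ attains a maximum, which must lie on
the boundary. So there are finitely many components.

We give $\Sigma_\rho$ the conformal metric $|y|^{-2}g$. It is complete, because
a path which leaves every compact subset of $\Sigma_\rho$ tends to $0$ and so
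has infinite length. Its curvature measure is
$(k_g+\Delta\log|y|)\,d\mu$. The negative part of this measure is finite by
lemma~\ref{curv}, (\ref{lap}) and the mass bound. Glue a disc along each
boundary circle, extend the metric smoothly, and apply Huber's theorem to each
component. We conclude that, outside a compact subset, $\Sigma_\rho$ is
conformally a finite disjoint union of punctured discs. On each of them the
inclusion into $M$ is $J$-holomorphic, has finite area, and tends to $x_0$ at
the puncture. By ii) it extends smoothly across the puncture.

Let $\Sigma$ be the Riemann surface obtained from $\CC\setminus S$ by filling
in these punctures, which are finite in number over each point of $S$. The
inclusion extends to a smooth proper $J$-holomorphic map $\Phi:\Sigma\to M$,
and $\Phi^{-1}(S)$ is the discrete set of added points. We finally return to
the original cycle $C$. Its multiplicity $\theta$ is locally constant on
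$\CC\setminus S$. It is therefore constant on each punctured disc and extends
to a locally constant function on $\Sigma$. As $S$ carries no mass,
$C(\psi)=\int_\Sigma\theta\,\Phi^*\psi$ for every smooth compactly supported
2-form $\psi$.\cqfd

\end{document}
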